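\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{assum}[prop]{Assumption}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ree}{Re}

\title[The Thin Obstacle Problem for Elliptic Systems]{The Thin Obstacle Problem for Elliptic Systems: Optimality of $H^2$ Regularity and Unbounded Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the thin obstacle problem in $n+1$ dimensions for symmetric elliptic systems with constant coefficients, a flat boundary and a zero obstacle for one component.\\
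We first show that in dimension four there are such systems with solutions which vanish to an arbitrarily small order at a free boundary point. Hence, from this dimension on, the $C^{1,1/2}$ regularity known for equations and for the Lam\'e system fails, no H\"older exponent is common to all systems, and the classical $H^2$ estimate is optimal. From dimension seven on we construct unbounded solutions. The main ingredients are a density result for the boundary operators of elliptic systems and a criterion which produces homogeneous solutions from sign conditions on Fourier transforms.\\
As a consequence, Signorini's problem for a homogeneous, anisotropic, linearly elastic body can have unbounded solutions in sufficiently high dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we ask whether the regularity theory of the \emph{thin obstacle} or \emph{Signorini problem} extends from equations to systems, the setting in which the problem was first posed. We show that it does not: the unilateral constraint alone can make the solution of a constant coefficient system unbounded.

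The set-up is as follows. Let $N\geq 1$ and let
\[
Q(\nabla w)=a^{ij}_{\alpha\beta}\,\p_iw^\alpha\p_jw^\beta,\qquad a^{ij}_{\alpha\beta}=a^{ji}_{\beta\alpha}\in\R,
\]
be a positive definite quadratic form on $N\times(n+1)$ matrices. We write $B_1^+=B_1\cap\{x_{n+1}\geq0\}$ and $B_1'=B_1\cap\{x_{n+1}=0\}$, and consider local minimizers of $\int_{B_1^+}Q(\nabla w)\,dx$ in
\[
\mathcal K:=\{v\in H^1(B_1^+,\R^N)\,|\ v^N\geq0\text{ on }B_1'\}.
\]
Equivalently, $w\in\mathcal K$ satisfies
\begin{equation}\label{eq:VI}
\int_{B_1^+}Q(\nabla w,\nabla(v-w))\,dx\geq0\quad\text{for all }v\in\mathcal K\text{ with }v=w\text{ near }\p B_1 .
\end{equation}
In terms of the tractions $t_\alpha=-a^{n+1,j}_{\alpha\beta}\p_jw^\beta$, this is the weak form of
\begin{align*}
\p_i a^{ij}_{\alpha\beta}\p_jw^\beta&=0\ \text{ in }B_1^+,\\
t_1=\dots=t_{N-1}=0,\quad w^N\geq0,\quad t_N\geq0,\quad w^Nt_N&=0\ \text{ on }B_1'.
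\end{align*}
As in frictionless contact, one component is constrained and the others are free. Tangential difference quotients show that every solution belongs to $H^2(B_{1/2}^+)$ (cf.\ \cite{Ki81}). For $N=1$ solutions are in $C^{1,1/2}(B^+_{1/2})$ \cite{AC06}.

\subsection{Main results}
Our first result shows that for general systems the $H^2$ estimate cannot be improved.

\begin{thm}[Optimality of $H^2$ regularity]\label{thm:four}
Let $n+1=4$. There is $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0)$ there exist $N$, a positive definite form $Q$ and a solution $w$ of \eqref{eq:VI} for which $w^N|_{B_1'}$ is non-zero and homogeneous of degree $\lambda$. In particular,
\[
w\notin C^{0,\alpha}(B_{1/2}^+)\ \text{ for }\alpha>\lambda,\qquad w\notin H^{s}(B_{1/2}^+)\ \text{ for }s>2+\lambda .
\]
\end{thm}

In dimension four a non-constant homogeneous trace of degree $\lambda\leq0$ is incompatible with $w\in H^2$. Thus the lower end of the range in Theorem \ref{thm:four} is sharp. In higher dimensions negative degrees do occur.

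\begin{thm}[Unbounded solutions]\label{thm:seven}
Let $n=2q+2$ with an integer $q\geq1$, and let $\lambda\in(1-q,2-q)$. Then there exist $N$, a positive definite form $Q$ and a solution $w$ of \eqref{eq:VI} for which $w^N|_{B_1'}$ is non-zero and homogeneous of degree $\lambda$. In particular, for $n+1=7$ there are solutions which are unbounded near the origin.
\end{thm}

A solution remains a solution if we add a tangential variable $y$ and add $|\p_yw|^2$ to $Q$. Hence the loss of regularity in Theorem \ref{thm:four} occurs for all $n+1\geq4$, and unbounded solutions exist for all $n+1\geq7$.

Finally, these examples can be realized in linear elasticity.

\begin{thm}[Linear elasticity]\label{thm:elast}
There exist a dimension $D$, a unit vector $e\in\R^D$ and a positive definite quadratic form $\mathcal W$ on symmetric $D\times D$ matrices with the following property. In the half-ball $\{x\in\R^D\,|\ |x|<1,\ x\cdot e>0\}$ the energy $\int\mathcal W(\sym\nabla U)\,dx$, subject to $U\cdot e\geq0$ on $\{x\cdot e=0\}$, has a local minimizer $U\in H^1$ which is unbounded near the origin.
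\end{thm}

We point out what is not proved here. The numbers $N$ and $D$ come from an approximation argument and are not explicit. We do not decide whether solutions are bounded in dimensions five and six. The optimal regularity for general anisotropic bodies in dimension three is not addressed either.

\subsection{Literature and context}
For equations, Athanasopoulos and Caffarelli \cite{AC06} proved the optimal $C^{1,1/2}$ regularity, and the free boundary was analyzed in \cite{ACS08}. This theory is very stable under changes of the coefficients. After Uraltseva's $C^{1,\alpha}$ estimates \cite{Ur87}, Koch, R\"uland and Shi \cite{KRS17} obtained the optimal regularity and the regularity of the regular free boundary for $W^{1,p}$ metrics. H\"older coefficients were treated in \cite{RS17}, and the structure of the remaining free boundary for Sobolev coefficients in \cite{AFS26}. In the setting of \cite{KRS17} the vanishing order at a free boundary point is $3/2$ or at least $2$.

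For the elastic problem, Fichera \cite{Fi64} proved existence and Kinderlehrer \cite{Ki81} developed the $H^2$ theory and its consequences in low dimensions. For the isotropic Lam\'e system, Schumann \cite{Sc89} obtained $C^{1,\alpha}$ regularity and Andersson \cite{An16} the optimal $C^{1,1/2}$ regularity. In the isotropic case the problem reduces to the obstacle problem for the half-Laplacian, see also \cite{RS22}. For more general non-local operators the regularity theory of \cite{CRS17} relies on a positive kernel. We are not aware of an earlier example of a constant coefficient system for which a solution of \eqref{eq:VI} fails to be $C^{1,1/2}$.

Several of our tools are borrowed. The reduction to a scalar pseudodifferential inequality on the boundary is that of \cite{Sc89}. Fitting the operator to a prescribed singularity goes back to De Giorgi \cite{DG68} and Maz'ya \cite{Ma68}. Maz'ya and Nazarov \cite{MN86} found irregular behavior for a constant coefficient operator at a conical boundary point. Realizing non-local energies by strongly penalized local ones is in the spirit of \cite{CS03}, and the use of signs of Fourier transforms of homogeneous functions is familiar from convex geometry \cite{Ko05}.

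\subsection{Difficulties and strategy}
After eliminating the free components, \eqref{eq:VI} becomes
\begin{equation}\label{eq:scalar}
u\geq0,\qquad m(D)u\geq0,\qquad u\,m(D)u=0\quad\text{ in }\R^n,
\end{equation}
where $m$ is positive, even and homogeneous of degree one. We need symbols without a maximum principle. The main difficulty is to obtain the two sign conditions in \eqref{eq:scalar} nevertheless.

We overcome it by splitting $m=b+m_1$. Here $b$ is close to $|\xi|$ and has a comparison principle. The part $m_1\geq0$ is very large, but it vanishes in the directions in which $\hat u$ is singular. Thus $h=m_1(D)u$ acts as a smooth force. If $u$ is concentrated near a thin cone $Z$, and if the force which it generates is slightly negative on $Z$ and positive away from $Z$, then the obstacle problem for $b$ with this force reproduces such a function $u$. A fixed point argument closes this loop. It also absorbs into $b$ the error made in replacing $m$ by the symbol of an actual system.

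It remains to find $Z$ and $m_1$. For Theorem \ref{thm:four} we use the four rays through the vertices of a regular tetrahedron. Planes which divide these rays symmetrically generate positive plane waves, from which we build deep wells around the rays. Other planes generate a force which lowers the bottom of the wells to zero. For Theorem \ref{thm:seven} we use quadratic cones in $\R^{q+2}\times\R^q$, whose Fourier transforms have different signs on the two sides of the dual cone.

\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the operators induced on the sphere. In Section \ref{sec:constr} we prove the criterion for the existence of homogeneous solutions (Proposition \ref{prop:crit}). We verify it in Section \ref{sec:four} for Theorem \ref{thm:four} and in Section \ref{sec:seven} for Theorem \ref{thm:seven}. Section \ref{sec:elast} contains the proof of Theorem \ref{thm:elast}.

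\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq3$, $S$ is the unit sphere of $\R^n$, and
\[
\tfrac{1-n}{2}<\lambda<1 .
\]

\subsection{Auxiliary results}
By a \emph{symbol} we mean a real, even function $m\in C^\infty(S)$, extended to $\R^n$ with homogeneity one. Thus the symbol $1$ is $|\xi|$.

If a distribution is homogeneous of degree $a$ and smooth away from the origin, then its Fourier transform is homogeneous of degree $-a-n$ and smooth away from the origin \cite[Theorems 7.1.16 and 7.1.18]{Ho90}. For $a>-n$, splitting off a neighborhood of the origin shows that the induced map on $C^\infty(S)$ is continuous, jointly in $a$. In particular, the inverse Fourier transform of a symbol $m$ agrees away from the origin with an even function $-K_m$ of degree $-n-1$, and
\begin{equation}\label{eq:kernel}
m(D)\varphi(x)=\frac12\int_{\R^n}\big(2\varphi(x)-\varphi(x+y)-\varphi(x-y)\big)K_m(y)\,dy .
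\end{equation}
Indeed, the two convolution kernels differ by first derivatives of the Dirac mass, and both are even. We fix $k_0=k_0(n)$ with $\|K_m\|_{L^\infty(S)}\leq C\|m\|_{C^{k_0}(S)}$. As $K_1=c_n|y|^{-n-1}$ with $c_n>0$, there is $\epsilon_0>0$ such that
\[
\tfrac12K_1\leq K_b\leq2K_1\quad\text{for all }b\in\mathcal B:=\{b\text{ a symbol}\,|\ \|b-1\|_{C^{k_0}(S)}\leq\epsilon_0\}.
\]

For a function $f$ on $S$ we put $u_f(x)=|x|^\lambda f(x/|x|)$. For a finite measure $\sigma$ on $S$ we define $u_\sigma$ correspondingly by
\[
\la u_\sigma,\varphi\ra=\int_0^\infty\int_S\varphi(ry)\,r^{\lambda+n-1}\,d\sigma(y)\,dr .
\]
Since $m(D)\varphi=O(|x|^{-n-1})$ for Schwartz functions $\varphi$, and $\lambda<1$, the distribution $m(D)u_\sigma$ is defined by duality. It is homogeneous of degree $\lambda-1$. We define the distribution $T_m\sigma$ on $S$ by
\[
m(D)u_\sigma=|x|^{\lambda-1}(T_m\sigma)(x/|x|)\quad\text{in }\R^n\setminus\{0\}.
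\]
The Fourier transform of $m(D)u_\sigma$ has degree $1-n-\lambda>-n$ and equals $m\hat u_\sigma$ away from the origin. Hence, if $m\hat u_\sigma$ is smooth away from the origin, then $m(D)u_\sigma$ is the inverse Fourier transform of this locally integrable function, and $T_m\sigma$ is smooth.

\begin{lem}\label{lem:T}
Let $m$ be a symbol, $b\in\mathcal B$ and $f,\varphi\in H^{1/2}(S)$.
\begin{itemize}
\item[(i)] $|\la T_mf,\varphi\ra|\leq C\|m\|_{C^{k_0}}\|f\|_{H^{1/2}}\|\varphi\|_{H^{1/2}}$. If $\varphi$ is smooth, then $\|T_b\varphi\|_{L^\infty}\leq C_\varphi$ and $|\la T_bf,\varphi\ra|\leq C_\varphi\|f\|_{L^1}$.
\item[(ii)] If $f,\varphi\geq0$ and $f\varphi=0$, then $\la T_bf,\varphi\ra\leq0$.
\item[(iii)] If $\supp f$ has measure at most $c$, then $\la T_bf,f\ra\geq c\|f\|_{H^{1/2}}^2$.
\end{itemize}
The constants do not depend on $b$.
\end{lem}

\begin{proof}
Fix a radial $\chi\in C_c^\infty(\{\frac12<|x|<2\})$ with $\int\chi^2r^{2\lambda+n-2}dr=1$, and put $v=\chi^2u_\varphi$. Then
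\[
\la T_mf,\varphi\ra=\int u_f\,m(D)v\,dx=\frac12\iint(u_f(x)-u_f(y))(v(x)-v(y))K_m(x-y)\,dx\,dy .
\]
This and \eqref{eq:kernel} give (i) and (ii). For $\varphi=f$ and $u=u_f$ we have
\[
(u(x)-u(y))(v(x)-v(y))=\big((\chi u)(x)-(\chi u)(y)\big)^2-u(x)u(y)(\chi(x)-\chi(y))^2 .
\]
As $|z|^2K_b(z)$ is locally integrable, we obtain $\la T_bf,f\ra\geq c\|f\|^2_{H^{1/2}}-C\|f\|^2_{L^2}$. By the inequalities of H\"older and Sobolev, the last term can be absorbed if $\supp f$ has small measure.
\end{proof}

\subsection{Notation}
\begin{itemize}
\item $\hat u(\xi)=\int u(x)e^{-ix\cdot\xi}dx$ for functions on $\R^n$, and $\theta=\xi/|\xi|$. For functions on the half-space we write $t=x_{n+1}$ and transform in the first $n$ variables.
\item $t_\pm^s$ equals $|t|^s$ if $\pm t>0$, and $0$ otherwise.
\item $\Sym^k$ is the space of symmetric $k$-tensors on $\R^n$. The contraction of $w\in\Sym^k$ with $\theta\in\R^n$ is $\theta\lrcorner w$.
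\item For a closed subgroup $G\subset O(n)$ and a compact invariant set $J\subset S$, $\mathcal P(J)$ is the set of $G$-invariant probability measures on $J$. It is convex and compact in the weak topology.
\end{itemize}

\section{Construction of Homogeneous Solutions}\label{sec:constr}

In this section we reduce Theorems \ref{thm:four} and \ref{thm:seven} to the following condition. It involves only non-negative symbols, which may vanish on large sets.

\begin{assum}\label{assum:H}
There are a closed subgroup $G\subset O(n)$, a non-empty compact invariant set $Z\subset S$ of measure zero, and a compact invariant neighborhood $J$ of $Z$. To each $\sigma\in\mathcal P(J)$ there are associated $G$-invariant symbols $m_\sigma,m'_\sigma\geq0$, which depend continuously on $\sigma$ in $C^\infty(S)$. The distributions
\[
h_\sigma:=T_{m_\sigma}\sigma,\qquad h'_\sigma:=T_{m'_\sigma}\sigma
\]
are continuous functions which depend continuously on $\sigma$ in $C(S)$, and
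\begin{itemize}
\item[(H1)] $h_\sigma=0$ on $Z$ and $h_\sigma>0$ on $S\setminus Z$,
\item[(H2)] $h'_\sigma<0$ on $Z$.
\end{itemize}
\end{assum}

\begin{prop}\label{prop:crit}
Let Assumption \ref{assum:H} hold. Then there exist $N$, a positive definite form $Q$ and a solution $w$ of \eqref{eq:VI} with $w^N=u_f$ on $B_1'$, where $f\in H^{1/2}(S)\cap L^\infty(S)$ is non-negative and non-zero.
\end{prop}

We first describe a dense class of symbols which come from systems. Then we solve an obstacle problem for the symbols in $\mathcal B$, and finally we combine the two.

\subsection{Symbols of elliptic systems}
Let $k\geq2$ be even and $c,L>0$. For a field $w$ with values in $\Sym^k$ we set
\begin{equation}\label{eq:Q1}
Q_1(\nabla w):=|\nabla w|^2+\frac L2\sum_{i,j=1}^n\big|e_j\lrcorner\p_iw-e_i\lrcorner\p_jw\big|^2 .
\end{equation}
Given $E\in\Sym^k$, we consider pairs $W=(w_0,w)$ with values in $\R\times\Sym^k$, together with
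\begin{equation}\label{eq:Q}
Q(\nabla W):=c^{-1}|\nabla w_0|^2+Q_1(\nabla w),\qquad \ell(W):=w_0+\la E,w\ra .
\end{equation}
The form $Q$ is positive definite. After a linear change of the unknowns, $\ell(W)$ is the last component.

Let $A(\theta)$ be the symmetric operator on $\Sym^k$ with $\la A(\theta)w,w\ra=|w|^2-|\theta\lrcorner w|^2$. It is non-negative, and its kernel is spanned by $\theta^{\otimes k}$. By rotation invariance its spectrum does not depend on $\theta\in S$. With $R(\theta):=(I+LA(\theta))^{1/2}$, the form $Q_1$ becomes $|\p_t\hat w|^2+|\xi|^2|R(\theta)\hat w|^2$ under the Fourier transform.

\begin{defi}\label{defi:att}
A symbol $m$ is \emph{attainable} if, for some $k,c,L,E$,
\[
\frac1{m(\theta)}=c+\la R(\theta)^{-1}E,E\ra\quad\text{for all }\theta\in S .
\]
\end{defi}

\begin{lem}[Density]\label{lem:dense}
Let $s\mapsto M_s$ be a continuous map from a compact space into the positive $G$-invariant symbols, with the $C^\infty(S)$ topology. Then there is a continuous family of attainable $G$-invariant symbols $\tilde M_s$ with $\|\tilde M_s-M_s\|_{C^{k_0}(S)}\leq\epsilon_0$ for all $s$.
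\end{lem}

\begin{proof}
Let $P_s$ be the expansion of $M_s^{-1/2}$ in spherical harmonics up to an even degree $k$. It is $G$-invariant and continuous in $s$. As $k\to\infty$ it converges in $C^{k_0}(S)$, uniformly in $s$. Since $P_s$ is even, $P_s(\theta)=\la E_s,\theta^{\otimes k}\ra$ for a unique $E_s\in\Sym^k$. This tensor is again invariant and continuous in $s$.

As $L\to\infty$, the operator $R(\theta)^{-1}$ converges in $C^\infty(S)$ to the projection onto $\theta^{\otimes k}$. Therefore $c+\la R(\theta)^{-1}E_s,E_s\ra\to P_s(\theta)^2$ as $L\to\infty$ and $c\to0$, uniformly in $s$. We choose first $k$, and then $L$ and $c$.
\end{proof}

\begin{lem}[Extension]\label{lem:ext}
Let $m$ be attainable, with $Q$ and $\ell$ as in \eqref{eq:Q}. Let $f\in H^{1/2}(S)$ satisfy
\begin{equation}\label{eq:LCP}
f\geq0,\qquad T_mf\geq0,\qquad\la T_mf,f\ra=0 .
\end{equation}
Then there is a solution $W$ of \eqref{eq:VI}, for the constraint $\ell(W)\geq0$, with $\ell(W)=u_f$ on $B_1'$.
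\end{lem}

\begin{proof}
\emph{Step 1: The Poisson operator.}
For $v\in H^{1/2}(\R^n)$ we define $\mathcal Ev=(w_0,w)$ by
\begin{equation}\label{eq:Poisson}
\hat w_0=c\,m(\theta)e^{-t|\xi|}\hat v,\qquad \hat w=m(\theta)\,e^{-t|\xi|R(\theta)}R(\theta)^{-1}E\,\hat v .
\end{equation}
This field solves the system for $t>0$. At $t=0$ we have $\ell(\mathcal Ev)=v$, $-c^{-1}\p_t\hat w_0=m(\xi)\hat v$ and $-\p_t\hat w=m(\xi)\hat v\,E$. Hence $\int Q(\nabla\mathcal Ev)=\la m(D)v,v\ra$, and
\begin{equation}\label{eq:Green}
\int_{t>0}Q(\nabla\mathcal Ev,\nabla\Psi)\,dx=\la m(D)v,\ell(\Psi)|_{t=0}\ra
\end{equation}
for all $\Psi\in H^1$ with bounded support. The multipliers of $\nabla\mathcal E$ have $\xi$-derivatives of order $j$ bounded by $C_j|\xi|^{1-j}$, uniformly in $t$. So the kernel of $\nabla\mathcal E$ is $O(|x'|^{-n-1})$ for $x'\in\R^n\setminus\{0\}$, uniformly in $t$.

\emph{Step 2: Extension of $u=u_f$.}
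By a dyadic decomposition and $\lambda>\frac{1-n}2$, we have $u\in H^{1/2}_{loc}(\R^n)$. With a radial dyadic partition of unity we write $u=\sum_{j\geq0}u_j$. Here $u_0$ has compact support and equals $u$ on $B_2'$, while $u_j$ is supported in $\{2^j\leq|x|\leq2^{j+2}\}$ for $j\geq1$. For $j\geq1$ we have $|\nabla\mathcal Eu_j|\leq C2^{j(\lambda-1)}$ in $B_1^+$. Thus
\[
W:=\mathcal Eu_0+\sum_{j\geq1}\big(\mathcal Eu_j-\mathcal Eu_j(0)\big)
\]
converges in $H^1(B_1^+)$. Since $\ell(\mathcal Eu_j(0))=u_j(0)=0$ for $j\geq 1$, we have $\ell(W)=u$ on $B_1'$. Summing \eqref{eq:Green} gives
\[
\int_{B_1^+}Q(\nabla W,\nabla\Psi)\,dx=\la\mu,\ell(\Psi)|_{t=0}\ra,\qquad\mu:=m(D)u\in H^{-1/2}_{loc}(\R^n),
\]
for all $\Psi\in H^1$ which vanish near $\p B_1$.

\emph{Step 3: The variational inequality.}
By \eqref{eq:LCP}, $\mu\geq0$ away from the origin, and $\la\mu,\chi u\ra=0$ for radial $\chi\in C_c^\infty(\R^n\setminus\{0\})$. By Hardy's inequality, cutting a function off in a shrinking ball around the origin converges in $H^{1/2}(\R^n)$. So both statements extend across the origin. Let $V$ be an admissible competitor, and let $\chi$ be a radial cut-off in $B_1$ which equals one on $\supp(V-W)$. Then
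\[
\int_{B_1^+}Q(\nabla W,\nabla(V-W))\,dx=\la\mu,\chi\ell(V)\ra-\la\mu,\chi u\ra\geq0 .\qedhere
\]
\end{proof}

\subsection{A barrier function and a comparison argument}

\begin{lem}\label{lem:obst}
Let Assumption \ref{assum:H} hold. After shrinking $J$, there are $\delta>0$ and $0<\epsilon_-\leq\epsilon_+$ with the following property. Put $g_\sigma:=h_\sigma+\delta h'_\sigma$. For each $\sigma\in\mathcal P(J)$ and each $G$-invariant $b\in\mathcal B$ there is a $G$-invariant $f\in H^{1/2}(S)\cap L^\infty(S)$, supported in $J$, such that
\begin{equation}\label{eq:obst}
f\geq0,\qquad T_bf+g_\sigma\geq0\ \text{ on }S,\qquad\la T_bf+g_\sigma,f\ra=0,\qquad\epsilon_-\leq\int_Sf\leq\epsilon_+ .
\end{equation}
The map $(\sigma,b)\mapsto f$ is continuous from $\mathcal P(J)\times C^{k_0}(S)$ to $H^{1/2}(S)$.
\end{lem}

\begin{proof}
As $Z$ is a compact null set, we can shrink $J$ so that Lemma \ref{lem:T} (iii) applies on $H_J:=\{f\in H^{1/2}(S)\,|\ \supp f\subset J\}$.

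\emph{Step 1: The barrier.}
Let $\psi_0\in C^\infty(S)$, $0\leq\psi_0\leq1$, be supported in the interior of $J$ and equal to one on an open neighborhood $U$ of $Z$. For $x\in U$, \eqref{eq:kernel} gives
\[
T_b\psi_0(x)=T_b1(x)+\int_{\R^n}|y|^\lambda\big(1-\psi_0(y/|y|)\big)K_b(x-y)\,dy .
\]
The first term is bounded. As $K_b$ is positive and not integrable at the origin, the second term tends to infinity, uniformly in $x$ and $b$, when the measure of $\supp\psi_0$ tends to zero. We fix $\psi_0$ such that $T_b\psi_0\geq1$ on $U$ for all $b\in\mathcal B$.

By (H1) and compactness, $h_\sigma\geq2c_0>0$ on $S\setminus U$ for all $\sigma$. Choose $\delta_1>0$ with $\delta_1|T_b\psi_0|\leq c_0$ for all $b$. Then choose $\delta>0$ with $\delta|h'_\sigma|\leq\min\{c_0,\delta_1\}$ for all $\sigma$. The function $\psi:=\delta_1\psi_0$ satisfies
\begin{equation}\label{eq:super}
T_b\psi+g_\sigma\geq0\quad\text{on }S .
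\end{equation}

\emph{Step 2: Comparison.}
A bounded coercive bilinear form, symmetric or not, has a uniquely solvable variational inequality on any non-empty closed convex set \cite[Chapter II]{KS80}. So there is a unique non-negative $f\in H_J$ with
\[
\la T_bf+g_\sigma,\varphi-f\ra\geq0\quad\text{for all }0\leq\varphi\in H_J .
\]
It is $G$-invariant by uniqueness, and it is continuous in $(\sigma,b)$ by Lemma \ref{lem:T} (i), (iii). Moreover $\la T_bf+g_\sigma,f\ra=0$, and $T_bf+g_\sigma\geq0$ in the interior of $J$.

Put $v=f-\psi$. The choice $\varphi=\min\{f,\psi\}$ and \eqref{eq:super} give $\la T_bv,v_+\ra\leq0$. By Lemma \ref{lem:T} (ii),
\[
\la T_bv_+,v_+\ra\leq\la T_bv_-,v_+\ra\leq0 .
\]
Hence $v_+=0$, that is, $0\leq f\leq\psi$. Applying Lemma \ref{lem:T} (ii) to $\psi-f$, we find $T_bf+g_\sigma\geq T_b\psi+g_\sigma\geq0$ outside $\supp\psi$. Thus $T_bf+g_\sigma\geq0$ on all of $S$.

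\emph{Step 3: Mass bounds.}
We take $\epsilon_+=\int\psi$. By (H1), (H2) and compactness, $g_\sigma\leq-c_1<0$ on a neighborhood of $Z$ which does not depend on $\sigma$. Fix a smooth $\varphi\geq0$ with integral one which is supported there. Then $c_1\leq\la T_bf,\varphi\ra\leq C_\varphi\int f$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:crit}}
The set $X:=\mathcal P(J)\times[\epsilon_-,\epsilon_+]$ is compact and convex. For $(\sigma,\epsilon)\in X$ we consider the positive symbol
\[
M_{\sigma,\epsilon}:=1+\epsilon^{-1}(m_\sigma+\delta m'_\sigma)\quad\text{on }S .
\]
Let $\tilde M_{\sigma,\epsilon}$ be the attainable symbols from Lemma \ref{lem:dense}. Then
\[
b_{\sigma,\epsilon}:=\tilde M_{\sigma,\epsilon}-\epsilon^{-1}(m_\sigma+\delta m'_\sigma)
\]
is $G$-invariant, belongs to $\mathcal B$, and is continuous on $X$. Let $f$ be the function which Lemma \ref{lem:obst} associates with $\sigma$ and $b=b_{\sigma,\epsilon}$. The map
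\[
(\sigma,\epsilon)\mapsto\Big(f\Big/\!\int_Sf,\ \int_Sf\Big)
\]
is continuous from $X$ to itself. By the Schauder--Tychonoff theorem it has a fixed point. There we have $f=\epsilon\sigma$, and so, with $m=\tilde M_{\sigma,\epsilon}$,
\[
T_mf=T_bf+T_{m_\sigma}\sigma+\delta T_{m'_\sigma}\sigma=T_bf+g_\sigma .
\]
By \eqref{eq:obst}, $f$ is a non-zero solution of \eqref{eq:LCP} for the attainable symbol $m$. Lemma \ref{lem:ext} concludes the proof. \qed

\section{Optimality of $H^2$ Regularity}\label{sec:four}

In this section $n=3$ and $0<\lambda<1$. We let
\[
Z:=\Big\{\tfrac1{\sqrt3}(s_1,s_2,s_3)\,\Big|\ s_i=\pm1,\ s_1s_2s_3=1\Big\}.
\]
Its symmetry group $G$ is generated by the permutations of the coordinates and by the half-turns about the coordinate axes. It acts transitively on $Z$. We fix $z_0\in Z$ and denote the uniform probability measure on $Z$ by $\sigma_0$. Each point of $\pm Z$ is fixed by a rotation of order three in $G$. Hence it is a critical point of every $G$-invariant function on $S$ which is differentiable there.

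\subsection{Plane waves}
Let $\mathcal G:=\{\theta\in S\,|\ \theta\cdot z\neq0\text{ for all }z\in Z\}$.

\begin{lem}\label{lem:waves}
Let $m$ be a symbol supported in $\mathcal G$. Let $J$ be so small that $\theta\cdot y\neq0$ for all $\theta\in\supp m$ and $y\in J$. Then $T_m\sigma\in C^\infty(S)$ depends continuously on $\sigma\in\mathcal P(J)$, and
\begin{equation}\label{eq:waves}
T_m\sigma(x)=C_\lambda\int_Sm(\theta)\,\beta(\theta,\sigma)\,(\theta\cdot x)_+^{\lambda-1}\,d\theta,
\end{equation}
where $C_\lambda=2(2\pi)^{-3}\Gamma(\lambda+3)\Gamma(1-\lambda)$ and
\[
\beta(\theta,\sigma):=\int_S\Big((\theta\cdot y)_-^{-\lambda-3}-\cos(\pi\lambda)\,(\theta\cdot y)_+^{-\lambda-3}\Big)\,d\sigma(y).
\]
\end{lem}

\begin{proof}
For $s>0$ and $t\neq0$ we have $\int_0^\infty r^{s-1}e^{-irt}dr=\Gamma(s)|t|^{-s}e^{-i\pi s\sgn(t)/2}$ in the sense of Abel. Near $\supp m$ this gives
\[
\hat u_\sigma(\theta)=\Gamma(\lambda+3)\int_S|\theta\cdot y|^{-\lambda-3}e^{-i\pi(\lambda+3)\sgn(\theta\cdot y)/2}\,d\sigma(y).
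\]
Hence $m\hat u_\sigma$ is smooth away from the origin, continuous in $\sigma$, and of degree $-\lambda-2$. Inverting in polar coordinates,
\[
T_m\sigma(x)=(2\pi)^{-3}\Gamma(1-\lambda)\int_Sm(\theta)\hat u_\sigma(\theta)|\theta\cdot x|^{\lambda-1}e^{i\pi(1-\lambda)\sgn(\theta\cdot x)/2}\,d\theta .
\]
The product of the two phase factors has real part $1$ if $\theta\cdot x$ and $\theta\cdot y$ have opposite signs, and $-\cos(\pi\lambda)$ otherwise. The symmetry $\theta\mapsto-\theta$ now yields \eqref{eq:waves}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}}
We verify Assumption \ref{assum:H} for small $\lambda>0$. Let us call a $G$-invariant, lower semi-continuous function on $S$ a \emph{well} if it vanishes on $Z$, is positive elsewhere, and is $C^2$ near $Z$ with positive definite Hessian on $Z$.

\emph{Step 1: A force which is negative on $Z$.}
Consider
\[
\Pi(\theta):=\Big(\sum_{z\in Z}(\theta\cdot z)^{-3}\Big)\Big(\sum_{z\in Z}(\theta\cdot z)^{-1}\Big).
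\]
For $\theta\in Z$ the numbers $\theta\cdot z$ are $1,-\frac13,-\frac13,-\frac13$, so $\Pi=(1-81)(1-9)>0$ on $\pm Z$. Fix a non-zero $G$-invariant symbol $m'\geq0$ supported in $\mathcal G\cap\{\Pi>0\}$, and put $F_\lambda:=T_{m'}\sigma_0$.

As $\lambda\to0$, $F_\lambda$ converges in $C^\infty(S)$ to a $G$-invariant function $F_0$. At points of $\pm Z$ we can pass to the limit in \eqref{eq:waves}. There $\beta(\theta,\sigma_0)$ tends to the odd function $-\frac14\sum_{z}(\theta\cdot z)^{-3}$. Averaging over $x\in Z$, we obtain
\[
F_0(z_0)=-F_0(-z_0)=-\frac{C_0}{32}\int_Sm'\,\Pi\,d\theta<0 .
\]
So for small $\lambda$ we have $F_\lambda\leq-c$ on $Z$, $F_\lambda\geq c$ on $-Z$, and $\|F_\lambda\|_{C^2}\leq C$.

\emph{Step 2: A model well.}
Let $\omega_\phi=(\cos\phi,\sin\phi)$ and $\gamma_\lambda^{-1}=\int_{-\pi/2}^{\pi/2}\cos^{\lambda-1}\phi\,d\phi$. For $y=\rho\,\omega_\vartheta\in\R^2\setminus\{0\}$ we have
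\begin{equation}\label{eq:p}
p(y):=\gamma_\lambda\int_0^{2\pi}(1+\cos4\phi)\,(\omega_\phi\cdot y)_+^{\lambda-1}\,d\phi=\rho^{\lambda-1}(1+a_\lambda\cos4\vartheta),
\end{equation}
where
\[
a_\lambda=\frac{(1-\lambda)(3-\lambda)}{(1+\lambda)(3+\lambda)}\in(0,1).
\]
This follows from the classical formula
\[
\int_{-\pi/2}^{\pi/2}\cos^s\phi\,\cos\nu\phi\,d\phi=\frac{\pi\,\Gamma(s+1)}{2^s\,\Gamma(\frac{s+\nu}2+1)\Gamma(\frac{s-\nu}2+1)} .
\]
By our convention the integral in \eqref{eq:p} is zero for $y=0$, and we put $p(0)=0$. Define $P(x):=\sum_{i<j}p(x_i,x_j)$ on $S$. As $\rho\leq1$,
\begin{equation}\label{eq:lower}
P(x)\geq2a_\lambda\sum_{i<j}(x_i^2-x_j^2)^2 .
\end{equation}
The right hand side vanishes only on $\pm Z$.

As $\lambda\to0$ we have $a_\lambda\to1$. Near $\pm Z$ the function $P$ therefore converges in $C^2$ to
\[
2\sum_{i<j}\frac{(x_i^2-x_j^2)^2}{(x_i^2+x_j^2)^{5/2}} ,
\]
which vanishes on $\pm Z$ and has positive definite Hessian there. Thus $\Lambda:=-P(z_0)/F_\lambda(z_0)$ is positive and tends to zero.

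For small $\lambda$ the function $P+\Lambda F_\lambda$ is strictly convex on fixed small geodesic discs centered at the points of $\pm Z$. These centers are critical points. The function is zero on $Z$ and positive on $-Z$. By \eqref{eq:lower} it is positive outside the discs. Hence it is a well. This determines $\lambda_0$, and from now on $\lambda\in(0,\lambda_0)$ is fixed.

\emph{Step 3: Removing the singular directions.}
The density $1+\cos4\phi$ vanishes to second order on $\frac\pi4+\frac\pi2\mathbb Z$. We multiply it by an even, $\frac\pi2$-periodic cut-off function, which vanishes near these points and equals one at distance greater than $\tau$ from them. The resulting change is bounded in $C^2$ and supported in a set of measure $O(\tau)$. Since $(\cos\phi)_+^{\lambda-1}$ is integrable, the angular profile of $p$ changes by $o(1)$ in $C^2$ as $\tau\to0$. This profile is bounded below by $1-a_\lambda>0$. So for small $\tau$ the argument of Step 2 still applies to the modified function $\tilde P$, and
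\[
H:=\tilde P+\tilde\Lambda F_\lambda,\qquad\tilde\Lambda:=-\tilde P(z_0)/F_\lambda(z_0)>0,
\]
is a well. We have $\tilde P(x)=\int(\theta\cdot x)_+^{\lambda-1}d\nu(\theta)$, where $\nu\geq0$ is an even, $G$-invariant measure on the three circles $\{\theta_i=0\}$. On these circles the points outside $\mathcal G$ correspond exactly to $\phi\in\frac\pi4+\frac\pi2\mathbb Z$. Hence $\supp\nu\subset\mathcal G$.

\emph{Step 4: Choice of the symbols.}
If $\theta_i=0$, then the half-turn about the $i$-th axis maps $\theta$ to $-\theta$ and preserves $\sigma_0$. Therefore, on $\supp\nu$,
\[
\beta(\theta,\sigma_0)=\beta(-\theta,\sigma_0)=(1-\cos\pi\lambda)\int_S(\theta\cdot y)_+^{-\lambda-3}d\sigma_0(y)>0 .
\]
Let $m_j$ be the convolution of the measure $\nu/(C_\lambda\beta(\cdot,\sigma_0))$ with a smooth, non-negative, zonal approximate identity on $S$ with shrinking support. For large $j$ these are non-negative $G$-invariant symbols, supported in a fixed compact subset of $\mathcal G$. Let $J_j$ be invariant compact neighborhoods which shrink to $Z$. For $\sigma\in\mathcal P(J_j)$ we set
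\[
\Lambda_{j,\sigma}:=-\frac{T_{m_j}\sigma(z_0)}{T_{m'}\sigma(z_0)},\qquad H_{j,\sigma}:=T_{m_j}\sigma+\Lambda_{j,\sigma}T_{m'}\sigma .
\]
We claim that, for large $j$, we have $\Lambda_{j,\sigma}>0$ and $H_{j,\sigma}$ is a well for all $\sigma\in\mathcal P(J_j)$.

To see this, take any sequence $\sigma_j\in\mathcal P(J_j)$. By invariance $\sigma_j\to\sigma_0$, so $T_{m'}\sigma_j\to F_\lambda$ in $C^2(S)$. By \eqref{eq:waves},
\[
T_{m_j}\sigma_j(x)=\int_S(\theta\cdot x)_+^{\lambda-1}d\nu_j(\theta),\qquad d\nu_j=C_\lambda m_j\beta(\cdot,\sigma_j)\,d\theta .
\]
The measures $\nu_j$ are non-negative for large $j$, and they converge weakly to $\nu$. On small fixed discs around $Z$ the kernel is smooth on the supports of these measures. Hence $\Lambda_{j,\sigma_j}\to\tilde\Lambda$ and $H_{j,\sigma_j}\to H$ in $C^2$ on these discs. If the discs are small enough, then for large $j$ the function $H_{j,\sigma_j}$ is strictly convex on them. It vanishes at their centers, which are critical points.

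The kernel is also lower semi-continuous. So $\liminf H_{j,\sigma_j}(x_j)\geq H(x)$ whenever $x_j\to x$. By compactness, $H_{j,\sigma_j}>0$ outside the discs for large $j$. This proves the claim.

We fix a large $j$ and set $J=J_j$, $m_\sigma=m_j+\Lambda_{j,\sigma}m'$ and $m'_\sigma=m'$. The claim gives (H1), Step 1 gives (H2), and Lemma \ref{lem:waves} gives the continuity in $\sigma$. Proposition \ref{prop:crit} now provides the solution $w$. A non-zero function of degree $\lambda$ is not in $C^{0,\alpha}$ near the origin if $\alpha>\lambda$. The last assertion of the theorem follows from the embedding $H^s(B_{1/2}^+)\subset C^{0,s-2}(B_{1/2}^+)$ for $2<s<3$. \qed

\section{Unbounded Solutions}\label{sec:seven}

In this section $p=q+2$, $n=p+q$, $G=O(p)\times O(q)$ and $\lambda\in(1-q,2-q)$. We put
\[
\kappa:=\frac{\lambda-1+q}2\in\Big(0,\frac12\Big),\qquad\gamma:=\frac{1-\lambda}2>0,\qquad\text{so that }\ \frac p2=\gamma+\kappa+1 .
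\]
We write $x=(y,z)$ and $\xi=(\eta,\zeta)$ in $\R^p\times\R^q$, and use the variables
\[
r=\frac{|y|^2}{|z|^2},\qquad r^*=\frac{|\zeta|^2}{|\eta|^2}.
\]

\subsection{Fourier transforms of invariant functions}
For $\Ree s>-p$ the Fourier transform of $|y|^s$ on $\R^p$ equals $2^{s+p}\pi^{p/2}\Gamma(\frac{s+p}2)\Gamma(-\frac s2)^{-1}|\eta|^{-s-p}$ away from the origin \cite{GS64}. If $\Ree s<0$, this holds on all of $\R^p$. Let $a$ be real and $-\frac p2<\Ree\alpha<\frac{a+q}2$. Taking products, the Fourier transform of $|z|^ar^\alpha$ on $\{\eta\neq0,\zeta\neq0\}$ is
\begin{equation}\label{eq:Mellin}
2^{a+n}\pi^{n/2}S_a(\alpha)\,|\eta|^{-p}|\zeta|^{-a-q}(r^*)^\alpha,\qquad S_a(\alpha):=\frac{\Gamma(\alpha+\frac p2)\,\Gamma(\frac{a+q}2-\alpha)}{\Gamma(\alpha-\frac a2)\,\Gamma(-\alpha)} .
\end{equation}
If in addition $\frac a2<\Ree\alpha<0$, this identity holds on all of $\R^n$. We use it together with the Mellin representation of $F\in C_c^\infty(0,\infty)$,
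\[
F(r)=\frac1{2\pi i}\int_{\Ree\alpha=\alpha_0}\tilde F(\alpha)r^\alpha\,d\alpha,\qquad\tilde F(\alpha)=\int_0^\infty F(r)r^{-\alpha}\frac{dr}r .
\]

\begin{lem}\label{lem:tails}
Let $0<r_1<r_2<\infty$, $J=S\cap\{r_1\leq r\leq r_2\}$ and $\sigma\in\mathcal P(J)$. Then $\hat u_\sigma$ is smooth and negative on $\{0<r^*<r_1\}$, and smooth and positive on $\{r_2<r^*<\infty\}$. On these sets it depends continuously on $\sigma$ in $C^\infty_{loc}$.
\end{lem}

\begin{proof}
We have $u_\sigma=|z|^\lambda F(r)$ with a non-zero measure $F\geq0$ on $[r_1,r_2]$. Assume first that $F$ is smooth, and put $s=\frac{\lambda+q}2$. We apply \eqref{eq:Mellin} with $a=\lambda$ under the Mellin integral.

For $r^*<r_1$ we move the contour to the right. This is allowed because $S_\lambda$ is polynomially bounded on the lines $\Ree\alpha=s+j+\frac12$, while there $|\tilde F(\alpha)|\leq C_l|\alpha|^{-l}r_1^{-\Ree\alpha}$ for every $l$. The residues at $\alpha=s+j$ give
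\[
\hat u_\sigma=\frac{2^{\lambda+n}\pi^{n/2}}{\Gamma(-s)\,|\eta|^{p}|\zeta|^{\lambda+q}}\sum_{j=0}^\infty\frac{\Gamma(s+1+j)\,\Gamma(s+\frac p2+j)}{j!\,\Gamma(s+1)\,\Gamma(\frac q2+j)}\int\Big(\frac{r^*}r\Big)^{s+j}F(r)\frac{dr}r .
\]
By mollification this formula extends to measures. All terms of the sum are positive. Since $s=\kappa+\frac12\in(0,1)$, we have $\Gamma(-s)<0$.

For $r^*>r_2$ we exchange the roles of $y$ and $z$. Now $s=\frac{\lambda+p}2=\kappa+\frac32\in(1,2)$, and $\Gamma(-s)>0$.
\end{proof}

\begin{lem}\label{lem:Phi}
For $r\geq0$ let
\[
\Phi(r):=\int_0^{\min\{1,1/r\}}v^{\gamma-1}(1-v)^\kappa(1-rv)^{\kappa-1}\,dv .
\]
\begin{itemize}
\item[(i)] $\Phi$ is positive and continuous on $[0,\infty)$, and analytic for $r\neq1$. The function $r^\gamma\Phi(r)$ has a positive limit at infinity. The maximum of $\Phi$ is attained only on a compact subset of $(1,\infty)$.
\item[(ii)] Let $F\in C_c^\infty(0,\infty)$. The inverse Fourier transform of $|\eta|^{-p}|\zeta|^{1-\lambda-q}F(r^*)$ is
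\[
c\,|z|^{\lambda-1}\int_0^\infty\Phi(r/t)F(t)\frac{dt}t ,
\]
where $c>0$ does not depend on $F$.
\end{itemize}
\end{lem}

\begin{proof}
On $[0,1]$ the function $\Phi$ is increasing because $\kappa<1$, and finite because $\kappa>0$. For $r\geq1$ a change of variables gives
\[
\Phi(r)=r^{-\gamma}\int_0^1v^{\gamma-1}(1-v/r)^\kappa(1-v)^{\kappa-1}\,dv .
\]
As $\kappa<\frac12$, we have $\int_0^1v^\gamma(1-v)^{2\kappa-2}dv=\infty$. Hence $\Phi'(r)\to+\infty$ as $r\searrow1$. This proves (i).

For $-\gamma<\Ree\alpha<0$, Fubini's theorem and Euler's beta integral give
\[
\int_0^\infty\Phi(r)r^{-\alpha}\frac{dr}r=\frac{\Gamma(\alpha+\gamma)\Gamma(\kappa+1)}{\Gamma(\alpha+\gamma+\kappa+1)}\cdot\frac{\Gamma(\kappa)\Gamma(-\alpha)}{\Gamma(\kappa-\alpha)}=\frac{\Gamma(\kappa)\Gamma(\kappa+1)}{S_{\lambda-1}(\alpha)} .
\]
In this strip \eqref{eq:Mellin} holds on $\R^n$ with $a=\lambda-1$. So (ii) follows from the Mellin representation of $F$.
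\end{proof}

\subsection{Proof of Theorem \ref{thm:seven}}
We verify Assumption \ref{assum:H}.

\emph{Step 1: The force.}
For $R>1$ we regard $\Phi(r)/\Phi(r/R)$ as a continuous function on $[0,\infty]$. As $R\to\infty$ it converges to $\Phi(r)/\Phi(0)$, uniformly on bounded sets. It is also bounded by $C\max\{r^{-\gamma},R^{-\gamma}\}$. By Lemma \ref{lem:Phi} (i) we can therefore fix $R$ and $1<r_1<r_2<R$ such that its maximum is attained only in $(r_1,r_2)$.

Let $F_1,F_2\geq0$ be smooth with $\int F_i\,dt/t=1$, supported in short intervals around $1$ and $R$, respectively. Put
\[
\hat h_i:=|\eta|^{-p}|\zeta|^{1-\lambda-q}F_i(r^*),\qquad i=1,2 .
\]
These functions are $G$-invariant, smooth away from the origin, and of degree $1-n-\lambda$. By Lemma \ref{lem:Phi}, $h_1$ and $h_2$ are positive on $S$. Since $\log\Phi$ is uniformly continuous as a function of $\log r$, the quotient $h_1/h_2$ converges uniformly to $\Phi(r)/\Phi(r/R)$ as the two intervals shrink.

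We choose the intervals so short that $\supp F_1\subset(0,r_1)$, $\supp F_2\subset(r_2,\infty)$, and the maximum $\Lambda$ of $h_1/h_2$ is attained only where $r_1<r<r_2$. There the quotient is analytic in $r$ and not constant. Hence
\[
h:=\Lambda h_2-h_1
\]
is non-negative on $S$, and its zero set $Z$ is a finite, non-empty union of orbits of $G$. It has measure zero and lies in the interior of $J:=S\cap\{r_1\leq r\leq r_2\}$.

\emph{Step 2: Choice of the symbols.}
For $\sigma\in\mathcal P(J)$ we define
\[
m_\sigma:=\frac{\Lambda\hat h_2-\hat h_1}{\hat u_\sigma},\qquad m'_\sigma:=-\frac{\hat h_1}{\hat u_\sigma},
\]
extended by zero outside the supports of the numerators. By Lemma \ref{lem:tails}, $\hat u_\sigma<0$ on $\supp\hat h_1$ and $\hat u_\sigma>0$ on $\supp\hat h_2$, away from the origin. So $m_\sigma$ and $m'_\sigma$ are smooth, non-negative, of degree one, and continuous in $\sigma$. They are $G$-invariant, and hence even. By construction, $T_{m_\sigma}\sigma=h$ and $T_{m'_\sigma}\sigma=-h_1<0$ on $S$. This gives (H1) and (H2).

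Proposition \ref{prop:crit} provides the solution $w$. For $q=2$ we have $n+1=7$ and $\lambda\in(-1,0)$. Then the trace of $w^N$ is unbounded near the origin, and so is $w$. \qed

\section{Linear Elasticity}\label{sec:elast}

In this last section we embed the preceding example into an elastic body. The tensor field becomes a family of anti-plane displacements, and the scalar $w_0$ becomes the normal displacement of an isotropic half-space.

\begin{proof}[Proof of Theorem \ref{thm:elast}]
Let $n=6$ and $\lambda\in(-1,0)$. By Section \ref{sec:seven} and the proof of Proposition \ref{prop:crit}, there is a non-zero solution $f$ of \eqref{eq:LCP} for an attainable symbol $m$. Let $k,c,L,E$ be its parameters, and put $u=u_f$ and $\mu=m(D)u$.

\emph{Step 1: Replacing the scalar component.}
For $v\in H^{1/2}(\R^n)$ we define a vector field $V=(V',V_{n+1})$ on $\{t>0\}$ by
\[
\hat V'=\tfrac i2\,\theta\,(1-t|\xi|)\,e^{-t|\xi|}\hat v,\qquad\hat V_{n+1}=\big(1+\tfrac12t|\xi|\big)e^{-t|\xi|}\hat v .
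\]
This is Boussinesq's solution for Poisson ratio zero. A direct computation gives $\Delta V+\nabla\operatorname{div}V=0$. At $t=0$ it gives $V_{n+1}=v$, $\p_tV'+\nabla'V_{n+1}=0$ and $\p_t\hat V_{n+1}=-\frac12|\xi|\hat v$. Hence
\[
2\int_{t>0}\sym\nabla V:\sym\nabla\Psi\,dx=\la|D|v,\Psi_{n+1}|_{t=0}\ra .
\]
So the energy $2|\sym\nabla V|^2$ induces the same boundary operator on $V_{n+1}$ as $|\nabla w_0|^2$ does on $w_0$.

In \eqref{eq:Poisson} we replace $w_0$ by the field $V$ with boundary datum $c\,m(\theta)\hat v$. The kernel bounds are unchanged, and the proof of Lemma \ref{lem:ext} applies as before. It gives $(V,w)\in H^1(B_1^+)$ which solves the variational inequality for the energy
\begin{equation}\label{eq:mixed}
2c^{-1}|\sym\nabla V|^2+Q_1(\nabla w)
\end{equation}
under the constraint $V_{n+1}+\la E,w\ra\geq0$. Moreover, $V_{n+1}+\la E,w\ra=u$ on $B_1'$.

\emph{Step 2: The elastic body.}
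Identify $\Sym^k$ isometrically with $\R^{N'}$. Let $D=n+1+N'$, with coordinates $(x,x'')\in\R^{n+1}\times\R^{N'}$, and let $e=e_{n+1}$. For a symmetric $D\times D$ matrix we set
\[
\mathcal W\begin{pmatrix}M_1&M_2^T\\M_2&M_3\end{pmatrix}:=2c^{-1}\big|M_1-2\sym(e\otimes M_2^TE)\big|^2+Q_1(2M_2)+|M_3|^2 ,
\]
where $M_1$ is of size $(n+1)\times(n+1)$. This form is positive definite.

Consider the displacement
\[
U(x,x''):=\big(V(x)+\la E,w(x)\ra e,\ w(x)\big).
\]
The blocks of $\sym\nabla U$ are $M_2=\frac12\nabla w$, $M_3=0$ and $M_1=\sym\nabla V+2\sym(e\otimes M_2^TE)$. Thus $\mathcal W(\sym\nabla U)$ equals \eqref{eq:mixed}, and $U\cdot e=V_{n+1}+\la E,w\ra$. The same identities hold for every displacement which does not depend on $x''$, since each of them can be written in this form.

Let $\Psi\in H^1$ vanish near the unit sphere of $\R^D$, and let $(U+\Psi)\cdot e\geq0$ on $\{x_{n+1}=0\}$. The stress of $U$ does not depend on $x''$. So the $x''$-derivatives of $\Psi$ do not contribute to $\int\mathcal W(\sym\nabla U,\sym\nabla\Psi)$. The remaining integral is non-negative on almost every slice $\{x''=\text{const}\}$ by Step 1. By convexity, $U$ is a local minimizer. Its normal component on the boundary is $u$, which is non-zero and homogeneous of negative degree. Hence $U$ is unbounded near the origin.
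\end{proof}

\end{document}
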